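\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,text={450pt,650pt},centering]{geometry}
\numberwithin{equation}{section}
\newtheorem{mydef}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\hh}{\mathbf{h}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\ep}{\epsilon}

\title{\bfseries Reflection algebra and the\\ surface free energy of the $XXZ$ chain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the surface free energy of the open $XXZ$ chain in its critical regime $-1<\Delta\le1$, at every positive temperature, with arbitrary magnetic fields at the two ends and none in the bulk. The formula is obtained from the six-vertex partition function with domain walls and one reflecting end. It involves a ratio of Fredholm determinants and a product over the unique solution of a system of Bethe equations. Nothing is assumed about Bethe roots or about the order of limits. At low temperature we prove that each end contributes $-T\log g$, where $g$ is the non-integer ground-state degeneracy predicted by Affleck and Ludwig.
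\end{abstract}

\tableofcontents

\section{Introduction}

Partition functions with domain-wall boundaries entered the theory of spin chains as the building blocks of norms of Bethe vectors \cite{Korepin,Izergin}. For open chains, which are governed by the reflection algebra \cite{Sklyanin}, the corresponding object has domain walls and one reflecting end. Tsuchiya wrote it as a determinant \cite{Tsuchiya}, and Galleas and Lamers characterized it by a functional equation and represented it as a multiple integral \cite{GL}. One reason given in \cite{GL} for seeking control of its homogeneous limit is thermodynamic. The free energy of an open $XXZ$ chain contains a term of order one in the length, the surface free energy, and this term is governed by the same partition function \cite{GBF,KP}.

The surface free energy carries universal information. Affleck and Ludwig predicted that at low temperature $T$ each end of a critical chain contributes $-T\log g$ to it, where $g$ depends only on the universality class of the boundary condition and is in general not an integer \cite{AL}. For the $XXZ$ chain with anisotropy $\Delta=\cos\gamma$, bosonization gives the two values \cite{Affleck}
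\begin{equation}\label{gvalues}
g_\parallel=(2\varkappa)^{-1/4},\qquad g_\perp=(\varkappa/2)^{1/4},\qquad \varkappa:=1-\gamma/\pi .
\end{equation}
The first belongs to a free end or an end in a longitudinal field. The second belongs to an end whose field has a transverse component.

The exact approach to such quantities is the quantum transfer matrix \cite{Suzuki}. For the bulk free energy it leads to an infinite system of Bethe equations \cite{Koma,Takahashi}, or equivalently to a nonlinear integral equation \cite{Kluemper,DdV}. G\"ohmann, Bortz and Frahm adapted it to open chains \cite{GBF}. Kozlowski and Pozsgay recognized Tsuchiya's determinant in the result and obtained a series of multiple integrals for longitudinal fields \cite{KP}. The same determinant later gave factorized formulae for overlaps of Bethe vectors with product states \cite{Pozsgay14,BDWC}, which were extended in \cite{Pozsgay18,JP}. From these Pozsgay and R\'akos derived an expression with Fredholm determinants for general boundary fields \cite{PR}. Its structure is familiar from $g$-functions in field theory \cite{Woynarovich,DFRT}. Related low-temperature and finite-size analyses can be found in \cite{BS,Recent}.

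The derivations in \cite{GBF,KP,PR} take three things for granted. The limit of infinite Trotter number should commute with that of infinite length. The largest eigenvalue of the quantum transfer matrix should be described by one particular set of Bethe roots. Finally, the limiting equations should determine these roots. For the periodic chain these points were established at sufficiently high temperature in \cite{GGKS}, a regime which says nothing about \eqref{gvalues}.

Here we prove a formula for the surface free energy, with the structure found in \cite{PR}, for all $-1<\Delta\le1$, all $T>0$ and all boundary fields, at zero bulk field. We then let $T\to0$ and prove \eqref{gvalues}. To our knowledge this is the first proof of the Affleck--Ludwig values for an interacting chain. The main tool is a partial-fraction identity of the kind used in \cite{PS} to construct the second solution of Baxter's equation. We observe that for real Bethe roots with consecutive quantum numbers its residues all have the same sign, while the function being expanded is non-negative on the real line. These two facts bound the normalized Gaudin matrix from above and below, uniformly in the temperature and in the Trotter number.

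The plan of the paper is the following. Section~\ref{sec:def} fixes the notation and recalls the results that we use. Section~\ref{sec:roots} locates the Bethe roots, Section~\ref{sec:surface} gives the surface free energy, and Section~\ref{sec:g} gives its low-temperature behavior. The isotropic chain is treated in Section~\ref{sec:xxx}. Section~\ref{sec:concl} lists what remains open, and four Appendices contain the deferred proofs.

\section{Definitions and conventions}
\label{sec:def}

\paragraph{The open chain.} For $\hh_\pm\in\mathbb R^3$ we consider the hamiltonian
\begin{equation}\label{ham}
H=\sum_{n=1}^{L-1}\bigl(\sigma^x_n\sigma^x_{n+1}+\sigma^y_n\sigma^y_{n+1}+\Delta\,\sigma^z_n\sigma^z_{n+1}\bigr)-\hh_-\!\cdot\boldsymbol\sigma_1-\hh_+\!\cdot\boldsymbol\sigma_L ,
\end{equation}
and put $Z_L=\Tr e^{-\beta H}$ with $\beta=1/T$. We write $h_\parallel=h^z$ and $h_\perp^2=(h^x)^2+(h^y)^2$. Until Section~\ref{sec:xxx} we take $\Delta=\cos\gamma$ with $0<\gamma<\pi$. Conjugation by $\sigma^z$ on the even sites reverses the sign of $\sigma^x\sigma^x+\sigma^y\sigma^y$ and at most rotates $\hh_+$ about the $z$-axis. Our results are invariant under that rotation, so the proofs will use the reversed sign. The letter $C$ denotes positive constants depending only on $\gamma$, and $x^\pm:=x\pm\ii\gamma/2$.

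\paragraph{The double-row monodromy matrix.} Let
\begin{equation}
\cR(z)=\begin{pmatrix}a(z)&0&0&0\\0&b(z)&c&0\\0&c&b(z)&0\\0&0&0&a(z)\end{pmatrix},\qquad
\begin{aligned}a(z)&=\sin(\gamma-z),\\ b(z)&=\sin z,\\ c&=\sin\gamma .\end{aligned}
\end{equation}
Up to a factor $\ii$ this is the $\cR$-matrix of \cite{GL} with spectral parameter $\ii z$ and anisotropy $\ii(\pi-\gamma)$. For a $2\times2$ matrix $\cK$ we set
\begin{equation}\label{double}
\mathcal T(z)=\cR_{0L}(z-\mu_L)\cdots\cR_{01}(z-\mu_1)\,\cK_0\,\cR_{01}(z+\mu_1)\cdots\cR_{0L}(z+\mu_L).
\end{equation}

\paragraph{Partition function with a reflecting end.} Take $L=N$ and $\cK=1$, and let $\mathcal B(z)$ be the upper right entry of \eqref{double}. Put $e(z,\mu)=a(z-\mu)b(z-\mu)a(z+\mu)b(z+\mu)$. Tsuchiya's formula \cite{Tsuchiya} for $\mathcal Z=\langle\downarrow\cdots\downarrow|\mathcal B(z_1)\cdots\mathcal B(z_N)|\uparrow\cdots\uparrow\rangle$ then reads
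\begin{equation}\label{tsuchiya}
\mathcal Z=\pm\frac{\prod_k2\sin z_k\cos\mu_k\ \prod_{k,l}e(z_k,\mu_l)\ \det\bigl[c/e(z_k,\mu_l)\bigr]}
{\prod_{k<l}\sin(z_k-z_l)\sin(z_k+z_l-\gamma)\sin(\mu_k-\mu_l)\sin(\mu_k+\mu_l)} .
\end{equation}

\paragraph{Trotter approximants.} Let $N=2M$ be even, let $0<\ep\le\gamma/2$, and define
\begin{equation}
\cK(\hh)=1+\frac{\tan\ep}{\sin\gamma}\,h^z\sigma^z+\frac{\sin\ep}{\sin\gamma}\,(h^x\sigma^x+h^y\sigma^y).
\end{equation}
Let $t=\tr_0\mathcal T(\ep)$ with $\cK=\cK(\hh_-)$ and all $\mu_n=0$, and put
\begin{equation}
Z_{L,N}(\hh_-,\hh_+)=(2c^{2L})^{-N}\Tr\bigl(\cK(\hh_+)_L\,t\bigr)^N .
\end{equation}
Since $\cR(0)/c$ is the permutation operator $P$, expansion to first order gives
\[
\cK(\hh_+)_L\,t/(2c^{2L})=1-\frac{\ep}{\sin\gamma}(H+\Delta L)+O(\ep^2).
\]
Hence $Z_{L,N}\to e^{-\beta\Delta L}Z_L$ in the \emph{Trotter limit}, where $N\to\infty$ with $\ep=\beta\sin\gamma/N$.

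\paragraph{Quantum transfer matrix.} We now read a lattice of $N$ double rows column by column. A column with inhomogeneity $\mu=-\ii x$ acts on $\mathrm{End}(\mathbb C^2)^{\otimes N}$ by $X\mapsto\cR(\ep-\mu)X\cR(\ep+\mu)$ in each factor. Identify the matrix unit $e_{rs}$ with $e_r\otimes e_{3-s}$. Transposing one factor of $\cR(z)$ and conjugating it by $\sigma^x$ gives $\cR(\gamma-z)$. The column therefore becomes an ordinary monodromy matrix on $2N$ sites,
\begin{equation}\label{qtm}
\prod_{k=1}^N\cR_{0,2k-1}(\ep+\ii x)\,\cR_{0,2k}(\gamma-\ep+\ii x)=\begin{pmatrix}\mathsf A(x)&\mathsf B(x)\\ \mathsf C(x)&\mathsf D(x)\end{pmatrix},
\end{equation}
where $0$ now labels the space of the column. The quantum transfer matrix is $\mathsf t=\mathsf A+\mathsf D$. The identity matrix and the trace both correspond to $\uparrow\downarrow+\downarrow\uparrow$. With $\Phi=(\uparrow\downarrow+\downarrow\uparrow)^{\otimes N}$ we thus have
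\begin{equation}\label{crossed}
Z_{L,N}(\hh,0)=(2c^{2L})^{-N}\langle\Phi|\,\mathsf t(0)^L\,|\cK(\hh)^{\otimes N}\rangle .
\end{equation}
Only the sector with $N$ down spins contributes to \eqref{crossed}. In this sector $\mathsf t(0)$ has non-negative entries, which are positive on the diagonal and for every exchange of neighboring spins. It is therefore primitive.

\paragraph{Bethe vectors.} Let $\lambda_1>\dots>\lambda_M>0$, and let $x_1<\dots<x_N$ be the numbers $\pm\lambda_j$. Put
\begin{equation}
D(x)=\bigl(\sinh^2x+\sin^2(\gamma/2-\ep)\bigr)^N,\qquad Q(x)=\prod_{j=1}^M(\sinh^2x-\sinh^2\lambda_j).
\end{equation}
The eigenvalues of $\mathsf A(x)$ and $\mathsf D(x)$ on the vector $|0\rangle$ with all spins up are $D(x^+)$ and $D(x^-)$. Set $|\Psi\rangle=\prod_k\mathsf B(x_k)|0\rangle$ and $\langle\Psi^*|=\langle0|\prod_k\mathsf C(x_k)$. By the algebraic Bethe ansatz \cite{KBI}, these satisfy the right and left eigenvalue equations of $\mathsf t(x)$ provided that the function $\Lambda$ in
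\begin{equation}\label{TQ}
\Lambda(x)Q(x)=D(x^+)Q(x-\ii\gamma)+D(x^-)Q(x+\ii\gamma)
\end{equation}
has no poles. The eigenvalue is then $\Lambda(x)$.

The overlaps with $\Phi$ are instances of \eqref{tsuchiya}. By construction, $\langle\Psi^*|\Phi\rangle$ is $\mathcal Z$ at $\mu_k=-\ii x_k$ and $z_k=\ep$. Transposition exchanges $\mathsf B$ with $\mathsf C$ and reverses the order of the sites, so $\langle\Phi|\Psi\rangle$ is the same quantity with $z_k=\gamma-\ep$.

\paragraph{Counting function.} For $0<\alpha<\pi$ let $\theta_\alpha(x)=2\arctan(\tanh x\cot\alpha)$, and write $\theta=\theta_\gamma$. For real $x$ we have $\sinh(x+\ii\alpha)=\ii\,|\sinh(x+\ii\alpha)|\,e^{-\ii\theta_\alpha(x)/2}$ and
\begin{gather}
\theta_\alpha'(x)=\frac{\sin2\alpha}{\sinh^2x+\sin^2\alpha}=\ii\coth(x+\ii\alpha)-\ii\coth(x-\ii\alpha),\label{thetap}\\
\int e^{\ii\omega x}\theta_\alpha'(x)\,\frac{\dd x}{2\pi}=\frac{\sinh(\pi/2-\alpha)\omega}{\sinh\pi\omega/2}.\label{fourier}
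\end{gather}
Let $K=\theta'/2\pi$, so that $1+\hat K(0)=2\varkappa$. Let $R$ be the Schwartz function with Fourier transform $\hat R=\hat K/(1+\hat K)$. The counting function is
\begin{equation}
\Theta(x)=N\theta_\ep(x)+N\theta_{\gamma-\ep}(x)-\sum_k\theta(x-x_k).
\end{equation}
The ratio of the first to the second term on the right of \eqref{TQ} is $e^{-\ii\Theta(x)}$.

\begin{mydef}
The numbers $\lambda_j$ form an \emph{ordered solution} if $\Theta(x_k)=(2k-N-1)\pi$ for all $k$.
\end{mydef}

For an ordered solution the Gaudin--Korepin formula \cite{Korepin,KBI} states that
\begin{equation}\label{gaudin}
|\langle\Psi^*|\Psi\rangle|=c^N\prod_k|D(x_k^+)|^2\prod_{k\ne l}\left|\frac{\sinh(x_k-x_l+\ii\gamma)}{\sinh(x_k-x_l)}\right|\,
\bigl|\det[\Theta'(x_k)\delta_{kl}+\theta'(x_k-x_l)]\bigr| .
\end{equation}
It is convenient to count roots from the largest one. For $x>0$ we set
\begin{equation}\label{YS}
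Y(x)=N\pi-\Theta(x),\qquad S(x)=2\pi\,\#\{j:\lambda_j>x\},
\end{equation}
and extend both functions to odd ones. Then $Y(\lambda_j)=(2j-1)\pi$, and for $x>0$
\begin{equation}\label{YN}
Y(x)=N\bigl[\pi-\theta_\ep(x)-\theta_{\gamma-\ep}(x)+\theta(x)\bigr]+\sum_j\vartheta(x,\lambda_j),
\end{equation}
where $\vartheta(x,\lambda)=\theta(x-\lambda)+\theta(x+\lambda)-2\theta(x)$. Note that $|\vartheta|+|\partial_x\vartheta|\le C\lambda^2$.

\section{Thermodynamics of the open chain}

\subsection{The Bethe roots}
\label{sec:roots}

Given an ordered solution, let $\nu$ be the measure with mass $\nu(x_k)=1/\Theta'(x_k)$ at $x_k$. Let $\sG$ be the matrix with entries $\sqrt{\nu(x_k)\nu(x_l)}\,\theta'(x_k-x_l)$. Its restrictions to even and odd vectors are
\begin{equation}\label{Gpm}
\sG^\pm_{jl}=\sqrt{\nu(\lambda_j)\nu(\lambda_l)}\,\bigl[\theta'(\lambda_j-\lambda_l)\pm\theta'(\lambda_j+\lambda_l)\bigr].
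\end{equation}
The next lemma shows that these definitions make sense, and it contains the a priori estimates used in the rest of the paper.

\begin{lemma}[Positivity]\label{lem:pos}
Every ordered solution has the following properties.
\begin{enumerate}
\item[(i)] $\Theta'(x_k)>0$ for all $k$, and $\nu$ gives mass at most $C$ to every unit interval.
\item[(ii)] On the real line the function $\xi(x)=\Lambda(x)/(2|Q(x+\ii\gamma)|^2)$ satisfies $C^{-1}\le\xi\le C$ and
\begin{equation}\label{charge}
\xi(x)+\int\theta'(x-y)\,\xi(y)\,\dd\nu(y)=1 .
\end{equation}
\item[(iii)] The spectrum of $\sG$ lies in a compact interval $I\subset(-1,\infty)$ depending only on $\gamma$.
\item[(iv)] $|Y-S|\le\pi$, and
\begin{equation}\label{nlie}
Y=Y_0+R*(Y-S),\qquad Y_0(x)=2N\arctan\frac{\sin(\pi\ep/\gamma)}{\sinh(\pi x/\gamma)} .
\end{equation}
In particular $Y-Y_0$ and its first two derivatives are bounded by $C$.
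\end{enumerate}
\end{lemma}

\begin{proof}
The function $F(x)=D(x)/(Q(x^+)Q(x^-))$ is $\ii\pi$-periodic and tends to $1$ as $\mathrm{Re}\,x\to\pm\infty$. Its poles are simple and lie at the points $x_k^\pm$. By the Bethe equations the residues at $x_k^+$ and $x_k^-$ are opposite. Hence \eqref{thetap} gives
\begin{equation}\label{sumrule}
F(x)=1-2\sum_kv_k\,\theta'_{\gamma/2}(x-x_k),\qquad 2\ii v_k=\frac{D(x_k^+)}{Q'(x_k)\,Q(x_k+\ii\gamma)} .
\end{equation}
The phase of $D(x^+)/Q(x+\ii\gamma)$ is $\ii^Ne^{-\ii\Theta(x)/2}$, which equals $(-1)^k\ii$ at $x=x_k$. The sign of $Q'(x_k)$ is $(-1)^k$. Therefore $v_k>0$. On the other hand $F=D/|Q(x^+)|^2\ge0$ on the real line, so that
\begin{equation}\label{key}
\sum_kv_k\,\theta'_{\gamma/2}(x-x_k)\le\tfrac12\qquad(x\in\mathbb R).
\end{equation}

By \eqref{TQ} we have $F(x^+)+F(x^-)=2\xi(x)$. Evaluating this sum from \eqref{sumrule} and from the definition of $F$ gives
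\begin{equation}\label{twoxi}
\xi(x)=1-\sum_kv_k\theta'(x-x_k)=\frac{D(x^+)\,\bigl(1+e^{\ii\Theta(x)}\bigr)}{2\,Q(x)\,Q(x+\ii\gamma)} .
\end{equation}
The last expression shows that $\xi(x_k)=v_k\Theta'(x_k)$. We now combine \eqref{key} with
\[
\frac{\theta'(x)}{\theta'_{\gamma/2}(x)}=2\cos\gamma\;\frac{\sinh^2x+\sin^2(\gamma/2)}{\sinh^2x+\sin^2\gamma}.
\]
For $\gamma\le\pi/2$ this ratio lies in $[0,2\cos\gamma]$, whence $1-\cos\gamma\le\xi\le1$. For $\gamma>\pi/2$ it is negative and bounded, whence $1\le\xi\le C$. Thus $\Theta'(x_k)>0$ and $v_k=\xi(x_k)\nu(x_k)$. Now \eqref{key} gives (i) and \eqref{twoxi} gives (ii).

The entries of $\sG$ all have one sign. By \eqref{charge}, $\sG$ maps the positive vector $\sqrt\nu\,\xi$ to $(\xi^{-1}-1)\sqrt\nu\,\xi$. Schur's test gives $\|\sG\|\le\sup|\xi^{-1}-1|$. For $\gamma>\pi/2$ this bound is at most $1-C^{-1}$. For $\gamma\le\pi/2$ it is at most $C$, and $\sG\ge0$ because $\hat K\ge0$. This proves (iii).

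Since $\xi>0$, \eqref{twoxi} shows that on the real line $\Theta$ is an odd multiple of $\pi$ only at the roots. Together with $Y(0^+)=N\pi$ and $Y(\infty)=0$ this gives $|Y-S|\le\pi$. The derivative of $Y-S$ is $2\pi$ times the counting measure of the roots, minus $\Theta'$. So
\[
\Theta'+K*\Theta'=N(\theta_\ep'+\theta_{\gamma-\ep}')-K*(Y-S)' .
\]
We divide by $1+\hat K$ in Fourier space. By \eqref{fourier} the first term on the right becomes $2\pi N\cosh(\gamma/2-\ep)\omega/\cosh(\gamma\omega/2)$, which is the Fourier transform of $-Y_0'$ taken away from the origin. Integration from $0$ gives \eqref{nlie}.
\end{proof}

We need two more lemmas before we can identify the dominant eigenvector. They also take care of the order of limits and of the boundary fields.

\begin{lemma}[Exchange of limits]\label{lem:exch}
For all $\ep$ one has
\begin{equation}\label{compare}
|Z_{L,N}(\hh_-,\hh_+)|\le\|\cK(\hh_-)\|^N\|\cK(\hh_+)\|^NZ_{L,N}(0,0).
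\end{equation}
For $\ep=\beta\sin\gamma/N$ there are numbers $\Lambda_N>0$, $A_N(\hh_-)$ and $B_N(\hh_+)$, with $A_N(0)B_N(0)>0$, such that $Z_{L,N}/\Lambda_N^L\to A_NB_N$ as $L\to\infty$. They converge in the Trotter limit. Their limits $\Lambda_\infty,A,B$ are continuous in $\beta$, and for some $\ell>0$
\begin{equation}\label{exch}
e^{-\beta\Delta L}Z_L=\Lambda_\infty^L\bigl(A(\hh_-)B(\hh_+)+O(e^{-L/\ell})\bigr).
\end{equation}
\end{lemma}
\begin{proof}
This follows from a renewal structure that is uniform in $N$. See Appendix~\ref{app:exch}.
\end{proof}

\begin{lemma}[Boundary fields]\label{lem:fields}
For every ordered solution,
\begin{equation}\label{wdef}
\langle\Psi^*|\cK(\hh)^{\otimes N}\rangle=\langle\Psi^*|\Phi\rangle\prod_jw_\hh(\lambda_j),\qquad
w_\hh(x):=1+\frac{h_\parallel^2\tanh^2x+h_\perp^2\sinh^2x}{\sin^2\gamma}.
\end{equation}
\end{lemma}
\begin{proof}
As a function of a boundary parameter, the overlap solves the functional equation \eqref{TQ}. See Appendix~\ref{app:fields}.
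\end{proof}

\begin{lemma}[Dominant eigenvector]\label{lem:PF}
For every even $N$ and $0<\ep\le\gamma/2$ there is an ordered solution for which $|\Psi\rangle$ is a Perron--Frobenius vector of $\mathsf t(0)$ in the sector with $N$ down spins. It satisfies
\begin{equation}\label{rootbound}
\sinh\lambda_j\le\frac{N\ep}{j\log2}.
\end{equation}
\end{lemma}

\begin{proof}
For any ordered solution, \eqref{gaudin} and Lemma~\ref{lem:pos} show that $\langle\Psi^*|\Psi\rangle\ne0$, so both Bethe vectors are eigenvectors. Suppose that they are the Perron--Frobenius vectors. By \eqref{crossed}, \eqref{compare} and Lemma~\ref{lem:fields},
\[
\prod_jw_\hh(\lambda_j)=\lim_{L\to\infty}\frac{Z_{L,N}(\hh,0)}{Z_{L,N}(0,0)}\le\|\cK(\hh)\|^N .
\]
Take $h_\parallel=0$ and $h_\perp=\sin\gamma/\sinh\lambda_j$. The left side is then at least $2^j$ and the right side is at most $\exp(N\ep/\sinh\lambda_j)$. This gives \eqref{rootbound}.

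For existence we use continuity, in the manner of \cite{YY}. As $\ep\to0$, the function $\Theta(\ep s)$ tends to $2N\arctan s$ if the $\lambda_j/\ep$ stay bounded. The implicit function theorem therefore gives ordered solutions for small $\ep$, with $\lambda_j/\ep\to\cot\frac{(2j-1)\pi}{2N}$. At $\ep=0$ each row of the lattice with periodic boundary conditions is a cyclic shift, and the two rows of a pair are inverse to each other. Hence $\Tr\mathsf t(0)^L=(2c^{2N})^L$ for all $L\ge1$, so $\mathsf t(0)$ has a single non-zero eigenvalue, which is simple. By Lemma~\ref{lem:pos}(ii), $\Lambda(0)\ge C^{-1}c^{2N}$. Thus $\Lambda(0)$ is the dominant eigenvalue for small $\ep$.

The Jacobian of the equations for $\lambda_1,\dots,\lambda_M$ is $\nu^{-1/2}(1+\sG^-)\nu^{-1/2}$, which is invertible. So the solution can always be continued locally in $\ep$. Along the way $\Lambda(0)$ remains dominant, because the Perron--Frobenius eigenvalue is simple and continuous. The roots stay bounded by \eqref{rootbound}, and they cannot merge because $\Theta$ takes different values at them. The solution therefore extends up to $\ep=\gamma/2$.
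\end{proof}

\subsection{The surface free energy}
\label{sec:surface}

The partition function \eqref{tsuchiya} enters through the following lemma.

\begin{lemma}[Homogeneous limit]\label{lem:overlap}
For every ordered solution,
\begin{equation}\label{udef}
2^{-N}\left|\frac{\langle\Phi|\Psi\rangle\langle\Psi^*|\Phi\rangle}{\langle\Psi^*|\Psi\rangle}\right|
=\xi(0)\,\frac{\det(1+\sG^+)}{\det(1+\sG^-)}\prod_ju(\lambda_j),
\end{equation}
where
\[
u(x):=\frac{\cosh^2x\,(\sinh^2x+\sin^2\gamma)}{\sinh^22x+\sin^2\gamma}.
\]
\end{lemma}
\begin{proof}
The determinant \eqref{tsuchiya} is evaluated in a basis adapted to $Q$. See Appendix~\ref{app:overlap}.
\end{proof}

In the Trotter limit the first term of \eqref{YN} tends to
\begin{equation}
y(x)=\frac{2\beta\sin^3\gamma\,\coth x}{\sinh^2x+\sin^2\gamma},
\end{equation}
and this suggests the following definition.

\begin{mydef}\label{def:thermal}
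A \emph{thermal sequence} is a sequence $\lambda_1>\lambda_2>\dots>0$ with $\sum\lambda_j^2<\infty$ such that the function
\[
Y(x)=y(x)+\sum_{j\ge1}\vartheta(x,\lambda_j)
\]
satisfies $Y(\lambda_j)=(2j-1)\pi$ for all $j$ and $|Y-S|\le\pi$ on $(0,\infty)$. Here $S$ is defined as in \eqref{YS}.
\end{mydef}

To a thermal sequence we attach the measure $\nu$ with masses $1/|Y'(\lambda_j)|$ at $\pm\lambda_j$, the infinite matrices \eqref{Gpm}, and the solution $\xi$ of \eqref{charge}.

\begin{theorem}\label{thm:main}
Let $-1<\Delta<1$ and $\beta>0$. There is exactly one thermal sequence. Its measure $\nu$ is finite, the operators $\sG^\pm$ are of trace class, and $1+\sG^\pm$ are positive and invertible. There is $\ell>0$ such that for all $\hh_\pm\in\mathbb R^3$, as $L\to\infty$,
\begin{equation}
\log Z_L=-\beta\bigl[Lf+f_s(\hh_-)+f_s(\hh_+)\bigr]+O(e^{-L/\ell}).
\end{equation}
The bulk and surface free energies are given by
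\begin{align}
e^{-\beta f}&=2e^{\beta\Delta}\,\xi(0)\prod_{j\ge1}\Bigl(1+\frac{\sinh^2\lambda_j}{\sin^2\gamma}\Bigr)^2,\label{bulk}\\
e^{-2\beta f_s(\hh)}&=\xi(0)\,\frac{\det(1+\sG^+)}{\det(1+\sG^-)}\prod_{j\ge1}u(\lambda_j)\,w_\hh(\lambda_j)^2 .\label{surface}
\end{align}
\end{theorem}

\begin{proof}
We use the solutions of Lemma~\ref{lem:PF} with $\ep=\beta\sin\gamma/N$.

\textit{Step 1.} Apply the Perron--Frobenius theorem to \eqref{crossed}. By Lemmas~\ref{lem:pos}(ii), \ref{lem:fields} and \ref{lem:overlap},
\begin{equation}\label{finiteN}
\begin{aligned}
\Lambda_N&=\Lambda(0)/c^{2N}=2\xi(0)\prod_j\Bigl(1+\frac{\sinh^2\lambda_j}{\sin^2\gamma}\Bigr)^2,\\
A_N(\hh)B_N(0)&=\xi(0)\,\frac{\det(1+\sG^+)}{\det(1+\sG^-)}\prod_ju(\lambda_j)\,w_\hh(\lambda_j).
\end{aligned}
\end{equation}
The absolute value in \eqref{udef} can be dropped, since $\Phi$ has non-negative components and the Perron--Frobenius vectors can be chosen positive.

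\textit{Step 2.} We let $N\to\infty$. By \eqref{rootbound}, $\lambda_j\le C\beta/j$. By \eqref{nlie}, $|Y_0(\lambda_j)-(2j-1)\pi|\le C$, so each $\lambda_j$ stays away from $0$. Pass to a subsequence along which every $\lambda_j$ converges. Then \eqref{YN} converges, with its derivative, uniformly on compact subsets of $(0,\infty)$. The limit of the roots is a thermal sequence. It satisfies \eqref{nlie} with
\begin{equation}\label{Y0}
Y_0(x)=\frac{2\pi\beta\sin\gamma}{\gamma\sinh(\pi x/\gamma)} .
\end{equation}

At finite $N$, put $\phi=Y_0/2N\in(0,\pi/2)$. Then
\[
|Y_0'|=\frac{2\pi N\cosh(\pi x/\gamma)\sin^2\phi}{\gamma\sin(\pi\ep/\gamma)}\ge\frac{Y_0^2}{C\beta}.
\]
Hence $\nu(\lambda_j)\le C\beta/j^2$ for all $j$ beyond an index independent of $N$. Also $\nu(\lambda_j)\le C$ for every $j$. It follows that $Y'(\lambda_j)<0$ in the limit, and that the masses converge in $\ell^1$. All the bounds in Lemma~\ref{lem:pos} pass to the limit.

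The limiting operator $\sG$ is semidefinite with finite trace, so it is of trace class. The Fredholm series of $\det(1+\sG^\pm)$ converge to those of the limit, by Hadamard's inequality and dominated convergence. The functions $\xi$ are bounded and equicontinuous by \eqref{charge}. They therefore converge locally uniformly to the solution of the limiting equation, which is unique because $1+\sG$ is invertible. The products in \eqref{finiteN} converge since the logarithms of their factors are $O(\lambda_j^2)$.

By Lemma~\ref{lem:exch}, equations \eqref{finiteN} now hold for $\Lambda_\infty$, $A$ and $B$. In particular
\begin{equation}\label{Aw}
A(\hh)/A(0)=\prod_{j\ge1}w_\hh(\lambda_j).
\end{equation}
As an entire function of $h_\perp$ this product determines the $\lambda_j$, so the whole sequence of solutions converges.

\textit{Step 3.} Reflecting the chain gives $A(\hh)B(0)=A(0)B(\hh)$. Hence
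\[
A(\hh_-)B(\hh_+)=A(0)B(0)\prod_jw_{\hh_-}(\lambda_j)\,w_{\hh_+}(\lambda_j)>0 ,
\]
and \eqref{exch} gives the stated asymptotics with \eqref{bulk} and \eqref{surface}. That there is no other thermal sequence is shown in Appendix~\ref{app:unique}.
\end{proof}

\begin{remark}
Away from the roots $Y-S=2\,\mathrm{Im}\log(1+e^{\ii Y})$. So \eqref{nlie} with \eqref{Y0} is the nonlinear integral equation of \cite{Kluemper,DdV}, written on the real line.
\end{remark}

\begin{remark}
The function $\log Z_L$ is convex in $\hh_-$, so its gradient converges as well. The magnetization of the first spin of the half-infinite chain is therefore exactly
\[
\langle\boldsymbol\sigma_1\rangle=T\sum_{j\ge1}\nabla_\hh\log w_\hh(\lambda_j).
\]
\end{remark}

\begin{remark}
At $\Delta=0$ we have $\sG=0$, $\xi=1$ and $\sinh2\lambda_j=4\beta/((2j-1)\pi)$. Then \eqref{surface} gives $e^{-2\beta f_s(0)}=e^{-\beta f}/(2\cosh2\beta)$. This agrees with the free-fermion formula $Z_L=\prod_{m=1}^L2\cosh\bigl(2\beta\cos\frac{\pi m}{L+1}\bigr)$ at zero fields.
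\end{remark}

\subsection{Boundary entropy}
\label{sec:g}

For a smooth even function $\varphi$ with bounded derivative, put
\begin{equation}
\mathsf e[\varphi]=\frac{\sin\gamma}{\gamma}\int_0^\infty\frac{\varphi'(x)}{\sinh(\pi x/\gamma)}\,\dd x .
\end{equation}

\begin{theorem}\label{thm:g}
Let $-1<\Delta<1$ and $\hh\in\mathbb R^3$. As $T\to0$,
\begin{equation}
f_s(\hh)=-\mathsf e\bigl[\tfrac12\log u+\log w_\hh\bigr]-T\log g+o(T),
\end{equation}
where $g=(2\varkappa)^{-1/4}$ if $h_\perp=0$, and $g=(\varkappa/2)^{1/4}$ if $h_\perp\ne0$.
\end{theorem}

\begin{proof}
We take the limit $\beta\to\infty$ in each factor of \eqref{surface}, using that the bounds in Lemma~\ref{lem:pos} do not depend on $\beta$.

\textit{Step 1.} Fix $X>0$. By \eqref{nlie} and \eqref{Y0}, we have $|Y'|\to\infty$ and $Y''/Y'^2\to0$ uniformly on $(0,X]$. Between consecutive roots $Y$ changes by $2\pi$, and $Y'$ changes by a factor $1+o(1)$. Therefore, uniformly for $\lambda_j\le X$,
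\[
\lambda_j-\lambda_{j+1}=2\pi\nu(\lambda_j)(1+o(1))\to0,\qquad
\int_{\lambda_{j+1}}^{\lambda_j}(Y-S)\,\dd x=o(\lambda_j-\lambda_{j+1}).
\]
It follows that $\nu\to\dd x/2\pi$ vaguely and that $Y-S\to0$ weak-$*$ in $L^\infty$. By \eqref{nlie} the functions $S-Y_0=R*(Y-S)-(Y-S)$ are uniformly bounded and also tend to $0$ weak-$*$.

The functions $\xi$ are bounded and equicontinuous. By \eqref{charge} and Lemma~\ref{lem:pos}(i), every locally uniform limit of them solves $\xi+K*\xi=1$. The only bounded solution is the constant $1-\hat R(0)$. Thus $\xi\to1/(2\varkappa)$ locally uniformly.

\textit{Step 2.} For $n\ge1$ the difference $\Tr(\sG^+)^n-\Tr(\sG^-)^n$ equals
\[
\int\theta'(s_1-s_2)\cdots\theta'(s_{n-1}-s_n)\,\theta'(s_n+s_1)\prod_i\dd\nu(s_i).
\]
The suprema of the integrand over unit cubes are summable. By Lemma~\ref{lem:pos}(i) and Step 1, the integral converges to $\int K^{*n}(2s)\,\dd s=\frac12\hat K(0)^n$. So for every polynomial $p$ with $p(0)=0$,
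\begin{equation}\label{poly}
\Tr p(\sG^+)-\Tr p(\sG^-)\to\tfrac12\,p(\hat K(0)).
\end{equation}
To extend this to the logarithm, let $\chi_s$ be the vector with components $\sqrt{\nu(\lambda_j)}\,\mathbf 1_{\lambda_j<s}$. Then $\|\chi_s\|^2\le C(1+s)$, and
\[
\sG^+-\sG^-=2\int_0^\infty\!\!\int_0^\infty\theta'''(s+t)\,\chi_s\chi_t^{\mathsf T}\,\dd s\,\dd t .
\]
Hence the trace norm of $\sG^+-\sG^-$ is at most $C$. Enlarge $I$ so that it contains $0$ and $\hat K(0)$. Differentiating along the segment from $\sG^-$ to $\sG^+$ gives
\[
|\Tr p(\sG^+)-\Tr p(\sG^-)|\le C\sup_I|p'| ,
\]
for polynomials and also for $\log(1+\cdot)$ minus a polynomial, provided $p(0)=0$. Approximating $\log(1+\cdot)$ in $C^1(I)$, we conclude from \eqref{poly} that
\[
\frac{\det(1+\sG^+)}{\det(1+\sG^-)}\to(2\varkappa)^{1/2}.
\]

\textit{Step 3.} Let $\varphi$ be smooth and even, with $\varphi(0)=0$ and $\varphi'$ bounded. Then
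\begin{equation}
\sum_j\varphi(\lambda_j)=\frac1{2\pi}\int_0^\infty\varphi'S\,\dd x=\beta\,\mathsf e[\varphi]+E[\varphi],\qquad
E[\varphi]:=\frac1{2\pi}\int_0^\infty\varphi'(S-Y_0)\,\dd x .
\end{equation}
By Step 1, $E[\varphi]\to0$ whenever $\varphi'$ is integrable. This applies to $\log u$, and to $\log w_\hh$ if $h_\perp=0$. In that case \eqref{surface} gives $g^2=(2\varkappa)^{-1}(2\varkappa)^{1/2}$, as claimed.

If $h_\perp\ne0$ the derivative of $\log w_\hh$ tends to $2$, and the largest roots contribute to $E$. Their contribution is fixed by \eqref{sumrule}. Let $\varphi_*(x)=\log\bigl(1+\sinh^2x/\cos^2(\gamma/2)\bigr)$. At $x=\ii\pi/2$, identity \eqref{sumrule} reads
\[
\left(\frac{\cos(\gamma/2-\ep)}{\cos(\gamma/2)}\right)^{2N}e^{-2\sum_j\varphi_*(\lambda_j)}=1+2\int\theta'_{(\pi-\gamma)/2}\;\xi\,\dd\nu .
\]
In the Trotter limit the first factor becomes $\exp(2\beta\sin\gamma\tan(\gamma/2))$.

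Suppose that $\psi$ is odd, analytic and bounded on the strip $|\mathrm{Im}\,x|\le\gamma/2$. Integrating $\psi(x)/\cosh(\pi x/\gamma)$ around the strip, with half-residues at $\pm\ii\gamma/2$, gives
\begin{equation}\label{strip}
\int_0^\infty\frac{\psi(x^+)+\psi(x^-)}{\sinh(\pi x/\gamma)}\,\dd x=-\ii\gamma\,\psi(\ii\gamma/2).
\end{equation}
With $\psi=\tanh$ this says that $\mathsf e[\varphi_*]=\sin\gamma\tan(\gamma/2)$. The terms linear in $\beta$ therefore cancel, and by Step 1 and \eqref{fourier}
\[
e^{-2E[\varphi_*]}=1+2\int\theta'_{(\pi-\gamma)/2}\;\xi\,\dd\nu\ \longrightarrow\ 1+\frac{1}{\varkappa}\cdot\frac\gamma\pi=\frac1\varkappa .
\]
Since $\log w_\hh-\varphi_*$ has an integrable derivative, $E[\log w_\hh]\to\frac12\log\varkappa$. Hence $g=(2\varkappa)^{-1/4}\varkappa^{1/2}=(\varkappa/2)^{1/4}$.
\end{proof}

\subsection{The isotropic chain}
\label{sec:xxx}

To reach $\Delta=1$ we multiply all rapidities and all angles other than $\gamma$ by $\gamma$, and let $\gamma\to0$. The weights become $1-z$, $z$ and $1$, the shift $\ii\gamma$ becomes $\ii$, and $\ep=\beta/N$. Moreover $\theta_\alpha(x)=2\arctan(x/\alpha)$, $\theta=\theta_1$, and
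\begin{equation}\label{rational}
y=\frac{2\beta}{x(1+x^2)},\quad u=\frac{1+x^2}{1+4x^2},\quad w_\hh=1+|\hh|^2x^2,\quad
\mathsf e[\varphi]=\int_0^\infty\frac{\varphi'(x)\,\dd x}{\sinh\pi x}.
\end{equation}

\begin{theorem}\label{thm:xxx}
For $\Delta=1$, Theorems~\ref{thm:main} and \ref{thm:g} hold with the functions \eqref{rational} and with $\sinh\lambda_j/\sin\gamma$ replaced by $\lambda_j$ in \eqref{bulk}. For every $\hh$ one has $g=2^{-1/4}$.
\end{theorem}

\begin{proof}
Now $\hat K=e^{-|\omega|}$ and $\varkappa=1$. The kernels decay only algebraically: $\theta'=O(x^{-2})$, $\theta'''=O(x^{-4})$, and $R$, $R'$, $R''$ are integrable. This is all the decay that was used. The proofs therefore apply as they stand, except at three places.

First, the lower bound on $\xi$ in Lemma~\ref{lem:pos} needs a different argument. We have $\theta'=\frac1{2\pi}\theta'_{1/2}*\theta'_{1/2}$ and $\int\theta'_{1/2}=2\pi$. So \eqref{key} gives $\frac12\le\xi\le1$.

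Second, an ordered solution at $\gamma=0$ has an invertible Jacobian by Lemma~\ref{lem:pos}. It is thus a limit of rescaled ordered solutions with $\gamma>0$, and Lemmas~\ref{lem:fields} and \ref{lem:overlap} follow by continuity.

Third, in Step 3 of Theorem~\ref{thm:g} we evaluate \eqref{sumrule} at $x=\ii$. With
\[
\varphi_*(x)=\log\bigl[(1+4x^2)(1+4x^2/9)\bigr],
\]
its Trotter limit is
\[
\exp\Bigl(\tfrac43\beta-\sum_j\varphi_*(\lambda_j)\Bigr)=1-2\int\theta'_{1/2}(\ii-s)\,\xi(s)\,\dd\nu(s).
\]
As $\beta\to\infty$ the right side tends to $1$, because both poles of $\theta'_{1/2}(\ii-s)$ lie in the upper half plane. Formula \eqref{strip}, for the strip of width one and $\psi=2x/(1+x^2)$, gives $\mathsf e[\varphi_*]=4/3$. Hence $E[\varphi_*]\to0$. The function $\log u$ has an integrable derivative, and so does $\log w_\hh-\frac12\varphi_*$ when $\hh\ne0$. Therefore $g=(2\varkappa)^{-1/4}=2^{-1/4}$ in all cases.
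\end{proof}

For two free ends, \eqref{rational} gives the zero-temperature limit $2f_s(0)\to\pi-1-2\log2$. This is the known surface energy of the Heisenberg antiferromagnet \cite{ABBBQ} in the normalization \eqref{ham}.

\section{Concluding remarks}
\label{sec:concl}

We have shown that the six-vertex partition function with a reflecting end determines the surface free energy of the critical $XXZ$ chain at every temperature, and that the resulting formula reproduces the Affleck--Ludwig degeneracies. Both results rest on the identity \eqref{sumrule}. On the real line it gives the uniform estimates. At an imaginary point it gives the ratio $g_\perp/g_\parallel=\varkappa^{1/2}$. For $\Delta<1$ this ratio is smaller than one, so an arbitrarily weak transverse field lowers the boundary entropy, as the $g$-theorem of \cite{AL} requires.

Three questions are not settled here. A magnetic field in the bulk moves the roots off the real line and destroys their pairing, so our argument does not cover the case studied in \cite{KP}, nor the boundary susceptibility. We have not treated the massive regime $\Delta>1$. Finally, Theorem~\ref{thm:g} keeps $\hh$ fixed as $T\to0$. If $h_\perp$ tends to zero together with $T$, one expects \eqref{Aw} to converge, after renormalization, to the partition function of the boundary sine-Gordon model \cite{FLS}. A proof would require the limit of the largest roots individually, whereas we have only needed the quantity $E[\varphi_*]$.

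\appendix

\section{Exchange of limits}
\label{app:exch}

Here we prove Lemma~\ref{lem:exch} with the loop representation of \cite{Toth,AN,Ueltschi}. Write $\check\cR=P\cR(\ep)$ and regard the auxiliary space as site $L+1$. Then
\[
t=\tr_{L+1}\bigl[\check\cR_{L,L+1}\cdots\check\cR_{12}\,\cK_1\,\check\cR_{12}\cdots\check\cR_{L,L+1}\bigr].
\]
With $\omega={\uparrow\downarrow}+{\downarrow\uparrow}$ and the weights $a,b,c$ taken at $\ep$,
\[
\check\cR=p_0+p_1P+p_2|\omega\rangle\langle\omega|,\qquad p_0=\tfrac{a+c-b}2,\quad p_1=\tfrac{a+b-c}2,\quad p_2=\tfrac{b+c-a}2 .
\]
These coefficients are non-negative, since $a,b,c$ are the sides of a triangle.

Each of the $L$ bonds carries $2N$ factors $\check\cR$. We expand all of them, and call a factor \emph{marked} if its second or third term is chosen. For given marks the sum over spins is a product over closed loops. Without fields each loop contributes $2$. With fields its contribution has modulus at most $2$ times the product of the norms of the matrices $\cK$ that it meets. This proves \eqref{compare}.

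Now let $\ep=\beta\sin\gamma/N$ and divide each $\check\cR$ by $p_0$. This multiplies $Z_{L,N}$ by the $L$-th power of $(c/p_0)^{2N}$, a number that converges as $N\to\infty$. Adding a mark changes the number of loops by at most one. So, without fields and given the marks on all other bonds, a bond is unmarked with probability at least $(1+2b/p_0)^{-2N}\ge\eta$. Here $\eta>0$ is independent of $N$ and locally uniform in $\beta$.

An unmarked bond cuts the chain into two independent parts. Let $\zeta_n$ be the total weight of $n$ sites without fields and without the auxiliary site. Then $\zeta_m\zeta_n\le\zeta_{m+n}\le\eta^{-1}\zeta_m\zeta_n$. Hence $\kappa=\lim\zeta_n^{1/n}$ exists and
\begin{equation}\label{kappa}
\eta\,\kappa^n\le\zeta_n\le\kappa^n .
\end{equation}
Let $z_n$ be the part of $\zeta_n$ in which every one of the $n-1$ bonds carries a mark. Let $z^-_n$, $z^+_n$ and $z_n^{-+}$ be the corresponding weights of a block containing the left end, the right end, or both. The right end includes the auxiliary site, whose bond is left unconstrained, and the factor $2^{-N}$. By the two estimates above, all these weights have modulus at most a constant times $(1-\eta)^n\kappa^n$, uniformly in $N$.

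Write $z(s)=\sum_nz_ns^n$, and similarly for the other weights. Decomposition into blocks gives
\begin{equation}\label{renewal}
\sum_n\zeta_ns^n=\frac{z(s)}{1-z(s)},\qquad
\sum_L\Bigl(\frac c{p_0}\Bigr)^{2NL}Z_{L,N}\,s^L=z^{-+}(s)+\frac{z^-(s)z^+(s)}{1-z(s)} .
\end{equation}
The four series $z,z^\pm,z^{-+}$ converge for $|s|<s_0/(1-\eta)$, where $s_0=1/\kappa$. By \eqref{kappa} we have $z(s_0)=1$. Since $z_n\ge0$ and $z_1=2$, this is a simple zero of $1-z$, and the only zero in $|s|\le s_0$. The coefficient of $s^L$ in the second series of \eqref{renewal} is therefore
\[
\kappa^L\left(\frac{z^-(s_0)\,z^+(s_0)}{s_0\,z'(s_0)}+O(e^{-L/\ell})\right)
\]
for some $\ell>0$. The amplitude is a product of a function of $\hh_-$ and a function of $\hh_+$, and it is positive at zero fields.

By inclusion and exclusion, each block weight is a polynomial in Trotter approximants of chains of bounded length. It therefore converges as $N\to\infty$, and its limit is continuous in $\beta$. By \eqref{kappa} the same is true of $\kappa$. The geometric bounds are uniform, so the amplitudes converge and the argument applies to the limit as well. This proves the lemma.

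\section{Boundary fields}
\label{app:fields}

Here we prove Lemma~\ref{lem:fields}. For homogeneous chains this dependence on the boundary parameters was conjectured in \cite{Pozsgay18} and derived in \cite{JP}. We need it for the staggered matrix \eqref{qtm}, and we obtain it from Baxter's equation. A similar role of the boundary coupling is known in the continuum \cite{FLS}.

Let $\rho=-\ii e^{\ii\alpha'}$ and
\begin{equation}\label{Kalpha}
\begin{aligned}
\cK_\alpha&=\begin{pmatrix}\rho\sin(\alpha-\ep)+\rho^{-1}\sin(\alpha+\ep)&\sin2\ep\\ \sin2\ep&\rho\sin(\alpha+\ep)+\rho^{-1}\sin(\alpha-\ep)\end{pmatrix}\\
&=2\cos\ep\,\bigl(\sin\alpha\sin\alpha'+\ii\cos\alpha\cos\alpha'\tan\ep\;\sigma^z+\sin\ep\;\sigma^x\bigr).
\end{aligned}
\end{equation}
Denote its diagonal entries by $p,m$ and its off-diagonal entry by $s$. Put $a_\pm=a(\ep\pm\alpha)$ and $b_\pm=b(\ep\pm\alpha)$, so that $p=\rho^{-1}b_+-\rho b_-$ and $m=\rho b_+-\rho^{-1}b_-$. As a matrix in the space of the column, $\cR(\ep-\alpha)\cK_\alpha\cR(\ep+\alpha)$ has the blocks
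\begin{align*}
X_{11}&=\begin{pmatrix}a_-a_+p&a_-b_+s\\ a_+b_-s&b_-b_+m+c^2p\end{pmatrix},&
X_{12}&=c\begin{pmatrix}a_-s&0\\ b_-m+b_+p&a_+s\end{pmatrix},\\
X_{21}&=c\begin{pmatrix}a_+s&b_+m+b_-p\\ 0&a_-s\end{pmatrix},&
X_{22}&=\begin{pmatrix}b_-b_+p+c^2m&a_+b_-s\\ a_-b_+s&a_-a_+m\end{pmatrix}.
\end{align*}
The addition formulae give
\begin{gather*}
a_-b_+-a_+b_-=c\sin2\alpha,\qquad b_+^2-b_-^2=s\sin2\alpha,\\
c^2-b_\mp^2=a_\mp\sin(\gamma+\ep\mp\alpha),\qquad cs=a_\pm b_\mp+b_\pm\sin(\gamma+\ep\mp\alpha).
\end{gather*}
From these one finds, entry by entry,
\begin{gather*}
X_{21}+\rho X_{22}=\rho\,(X_{11}+\rho X_{12}),\\
X_{11}+\rho X_{12}=a_-b_+\,\cK_{\alpha-\gamma+\pi},\qquad X_{22}-\rho X_{12}=a_+b_-\,\cK_{\alpha+\gamma+\pi}.
\end{gather*}
Thus conjugation by $\bigl(\begin{smallmatrix}1&0\\ \rho&1\end{smallmatrix}\bigr)$ in the space of the column makes $X$ triangular, as in Baxter's construction of the $Q$-operator \cite{Baxter}. Taking the trace of a product of $N$ such matrices, we get for $x=\ii\alpha$
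\begin{equation}\label{TK}
\mathsf t(x)\,\cK_\alpha^{\otimes N}=D(x^+)\,\cK_{\alpha-\gamma+\pi}^{\otimes N}+D(x^-)\,\cK_{\alpha+\gamma+\pi}^{\otimes N}.
\end{equation}

Let $W(x)=\langle\Psi^*|\cK_{-\ii x}^{\otimes N}\rangle$. In the sector with $N$ down spins the two off-diagonal entries of $\cK$ occur equally often, so an even number of diagonal entries occurs. Hence $W$ is a Laurent polynomial in $e^{2x}$ with exponents between $-M$ and $M$. By \eqref{TK} it solves \eqref{TQ} with the same $\Lambda$ as $Q$.

Put $\Omega(x)=W(x^+)Q(x^-)-W(x^-)Q(x^+)$. The two equations imply that $\Omega/D$ has period $\ii\gamma$. Its only possible poles are $\pm\ii(\gamma/2-\ep)$ modulo $\ii\pi$, and the shift by $\mp\ii\gamma$ moves each of them to a regular point. So $\Omega/D$ is entire. It vanishes as $\mathrm{Re}\,x\to\pm\infty$, because the leading terms in $\Omega$ cancel. Hence $\Omega=0$, and $W/Q$ has period $\ii\gamma$. The poles of $W/Q$ would be real modulo $\ii\pi$, so it has none and is constant.

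The second line of \eqref{Kalpha} is symmetric in $\alpha$ and $\alpha'$. The overlap is therefore a constant multiple of $Q(\ii\alpha)Q(\ii\alpha')$. With $k_0=\sin\alpha\sin\alpha'$, $k_3=\ii\cos\alpha\cos\alpha'$ and $k_1=1$ we have
\[
Q(\ii\alpha)Q(\ii\alpha')=\prod_j\cosh^2\lambda_j\,\bigl(k_0^2+k_3^2\tanh^2\lambda_j+k_1^2\sinh^2\lambda_j\bigr).
\]
The pairs $(k_0,k_3)$ obtained in this way fill an open set. By homogeneity, the overlap with $(k_0+k_3\tan\ep\,\sigma^z+k_1\sin\ep\,\sigma^x)^{\otimes N}$ is a constant multiple of the right side for all $k_0,k_1,k_3$. The value at $(k_0,k_1,k_3)=(1,0,0)$ fixes the constant. Finally, the overlap depends on the off-diagonal entries only through their product. This gives \eqref{wdef}.

\section{Homogeneous limit}
\label{app:overlap}

Here we prove Lemma~\ref{lem:overlap}. The passage from Tsuchiya's determinant to a Gaudin-like one goes back to \cite{KP,BDWC}. We need it with staggering and with its exact normalization.

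In \eqref{tsuchiya} put $\mu_l=-\ii x_l$, where the $x_l$ are for the moment arbitrary. Let $d_k(x)=\sinh^2x+\sin^2(\gamma/2-z_k)$, $D=\prod_kd_k$ and $P_k=D/d_k$. Then
\[
e(z_k,-\ii x)=d_k(x^+)d_k(x^-),\qquad d_k(x^+)-d_k(x^-)=\ii c\sinh2x ,
\]
and by Cauchy's determinant the denominator of \eqref{tsuchiya} is $\pm\det P_k(x_l)$. Therefore
\begin{equation}\label{Zpoly}
|\mathcal Z|=\prod_k\left|\frac{\sin z_k}{\sinh x_k}\right|\cdot\left|\frac{\det(\mathsf WP_k)(x_l)}{\det P_k(x_l)}\right|,
\end{equation}
where $(\mathsf WP)(x)=D(x^+)P(x^-)-D(x^-)P(x^+)$. The ratio of determinants is the same for every basis $P_k$ of the polynomials of degree less than $N$ in $\sinh^2x$. We may thus set all $z_k$ equal to $z=\ep$ or to $z=\gamma-\ep$. In both cases $D$ becomes the function of Section~\ref{sec:def}.

Now let the $x_l$ tend to the numbers $\pm\lambda_j$. Since $P_k$ is even and $\mathsf WP_k$ is odd, both determinants turn into determinants of values and first derivatives at $\lambda_1,\dots,\lambda_M$. We write the polynomials as $P(x)=Q(x^+)Q(x^-)\,r(x)$, where
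\[
r(x)=\sum_{l,\pm}r_l^\pm\bigl[\coth(x-\lambda_l^\pm)-\coth(x+\lambda_l^\pm)\bigr]=\sum_{l,\pm}\frac{r_l^\pm\sinh2\lambda_l^\pm}{\sinh^2x-\sinh^2\lambda_l^\pm},
\]
and use the $r_l^\pm$ as coordinates. Introduce the positive numbers
\begin{gather*}
U=\prod_{j<l}\bigl|\sinh(\lambda_j-\lambda_l)\sinh(\lambda_j+\lambda_l)\bigr|,\\
V=\prod_{j<l}\bigl|\sinh(\lambda_j-\lambda_l+\ii\gamma)\sinh(\lambda_j+\lambda_l+\ii\gamma)\bigr|,\\
p=\prod_j\sinh2\lambda_j,\qquad m=\prod_j|\sinh(2\lambda_j+\ii\gamma)|,\qquad \mathcal D=\prod_j|D(\lambda_j^+)| .
\end{gather*}

The determinant in the denominator is a product of three factors. The normalization of the basis gives $m^2$. The Vandermonde determinant of the nodes $\sinh^2\lambda_l^\pm$ gives $c^MpU^2V^2$. The confluent Vandermonde determinant at the points $\lambda_j$ gives $pU^4$. So its modulus is $c^Mm^2p^2U^6V^2$.

For the numerator we write
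\[
(\mathsf WP)(x)=Q(x)D(x^-)Q(x+\ii\gamma)\,\bigl[e^{-\ii\Theta(x)}r(x^-)-r(x^+)\bigr].
\]
The prefactor has a simple zero at $\lambda_j$, and the product over $j$ of the moduli of its derivatives is $pU^2\cdot\mathcal D\cdot c^MmV^2$. The determinant is, up to a phase, the square of this product times the determinant of the residues and constant terms of the bracket at the points $\lambda_j$. The residue at $\lambda_j$ is $-(r_j^++r_j^-)$. So it suffices to compute the constant terms for $r_l^+=-r_l^-=1$, with all other coordinates zero. For this choice
\[
r(x^+)+r(x^-)=\ii\theta'(x-\lambda_l)+\ii\theta'(x+\lambda_l).
\]
The remaining part of the bracket is $(e^{-\ii\Theta(x)}+1)\,r(x^-)$, which tends to $-\ii\Theta'(\lambda_j)\delta_{jl}$ at $\lambda_j$. The constant terms thus form the matrix $-\ii G^+$, where
\[
G^\pm_{jl}=\Theta'(\lambda_j)\delta_{jl}+\theta'(\lambda_j-\lambda_l)\pm\theta'(\lambda_j+\lambda_l).
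\]
Collecting these results in \eqref{Zpoly}, and evaluating \eqref{gaudin} in the same notation, we obtain
\[
|\mathcal Z|=\frac{\sin^Nz}{\prod_j\sinh^2\lambda_j}\,\frac{c^M\mathcal D^2V^2}{U^2}\det G^+,\qquad
|\langle\Psi^*|\Psi\rangle|=\frac{c^N\mathcal D^4V^4m^2}{U^4p^2}\det G^+\det G^- .
\]
The left side of \eqref{udef} is therefore
\[
\bigl(\sin\ep\sin(\gamma-\ep)\bigr)^N\,\frac{\det G^+}{\det G^-}\prod_j\frac{\coth^2\lambda_j}{\sinh^22\lambda_j+\sin^2\gamma}.
\]
The ratio of determinants equals $\det(1+\sG^+)/\det(1+\sG^-)$. By \eqref{TQ} at $x=0$ and the definition of $\xi$,
\[
\bigl(\sin\ep\sin(\gamma-\ep)\bigr)^N=D(\ii\gamma/2)=\xi(0)\,Q(0)\,Q(\ii\gamma)=\xi(0)\prod_j\sinh^2\lambda_j\,(\sinh^2\lambda_j+\sin^2\gamma).
\]
This gives \eqref{udef}.

\section{Uniqueness of the thermal sequence}
\label{app:unique}

Let $\lambda_j(\beta)$ be the thermal sequence constructed in the proof of Theorem~\ref{thm:main}. Let $\tilde\lambda_j$ be any thermal sequence for the same $\beta$, with functions $\tilde Y$ and $\tilde S$.

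\paragraph{The case $\gamma\le\pi/2$.} For $\gamma=\pi/2$ we have $Y=\tilde Y=y$, which is strictly decreasing, so there is nothing to prove. Let $\gamma<\pi/2$. The function $Y-\tilde Y$ is bounded, so $S-\tilde S$ is bounded, and it has compact support. From $\vartheta(x,\lambda)=\int_0^\lambda[\theta'(x+s)-\theta'(x-s)]\,\dd s$ we get
\[
Y-\tilde Y=-K*(S-\tilde S).
\]
The inequalities $|Y-S|\le\pi$ and $|\tilde Y-\tilde S|\le\pi$ imply $(Y-\tilde Y)(S-\tilde S)\ge0$ pointwise. Integration gives $\int\hat K\,|\widehat{S-\tilde S}|^2\le0$. Since $\hat K>0$, it follows that $S=\tilde S$.

\paragraph{The case $\gamma>\pi/2$.} Here $\vartheta(x,\lambda)$ is increasing in $\lambda$ for $x>0$, and we compare $\tilde\lambda$ with $\lambda(\beta')$ as $\beta'$ varies. We use three facts.

First, each $\lambda_j(\beta')$ is continuous in $\beta'$. Indeed, \eqref{rootbound} gives compactness, and any limit point is identified by \eqref{Aw} and the continuity of $A$.

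Second, $j\lambda_j(\beta')\to\beta'\sin\gamma/\pi$ as $j\to\infty$, locally uniformly in $\beta'$, by \eqref{nlie} and \eqref{Y0}. Likewise $j\tilde\lambda_j\to\beta\sin\gamma/\pi$, because $\tilde Y-y$ is bounded.

Third, for large $\beta'$ we have $\lambda_j(\beta')>\tilde\lambda_j$ for all $j$, since $Y_0(\lambda_j)\le Cj$. For small $\beta'$ we have $\lambda_j(\beta')<\tilde\lambda_j$ for all $j$, by \eqref{rootbound}.

Now decrease $\beta'$ from a large value, and suppose that the strict inequality first fails at some $\beta^*>\beta$. By the first two facts, $\lambda_j(\beta^*)\ge\tilde\lambda_j$ for all $j$, with equality for some $j$. At that common root the function $Y$ belonging to $\beta^*$ is strictly larger than $\tilde Y$, because $y$ increases strictly with $\beta$ and $\vartheta$ increases with $\lambda$. But both functions equal $(2j-1)\pi$ there, a contradiction. Hence $\lambda_j(\beta)\ge\tilde\lambda_j$ for all $j$. Increasing $\beta'$ from a small value gives the opposite inequality, and the two sequences coincide.

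\end{document}
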